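\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{assumption}{Assumption $\star$}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\LGW}{\mathsf{LGW}}
\newcommand{\Disc}{\mathsf{Disc}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
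\newcommand{\bp}{\mathbf{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}

\title{A log-open correspondence with real discs for all Looijenga pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Up to deformation and corner blowups, every Looijenga pair is defined over the real numbers and contains a distinguished Lagrangian plane. We prove that its all-genus logarithmic Gromov--Witten series with a $\lambda_g$ insertion is a signed count of holomorphic discs with boundary on this plane. The genus parameter is dual to the area enclosed by the boundary of the disc. The correspondence holds for any number of boundary components and arbitrary tangency orders, and the discs form a finite set. For curves of primitive class meeting the boundary only once, the discs account exactly for the difference between the all-genus BPS polynomial and its genus zero part. As an application, the topological vertex amplitudes of the two-component log-open correspondence become counts of discs.
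\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Bousseau, Brini and van Garrel \cite{BBvG} conjectured that the higher genus logarithmic invariants of certain Looijenga pairs are open invariants of toric Calabi--Yau threefolds. Schuler \cite{Sch} proved this for pairs with two boundary components satisfying a positivity and a toric deformation condition. The threefold is only available for special pairs, and its open invariants are defined by torus localisation. It is natural to ask whether the invariants of \emph{every} Looijenga pair count actual curves with Lagrangian boundary. We answer this by comparing the following two theories.

\begin{itemize}
\item \textbf{Logarithmic Gromov--Witten theory} of a Looijenga pair $(Y|D)$. The invariant
\[
\LGW_{g,\bp,\beta}(Y|D)\in\Q
\]
counts genus $g$ curves of class $\beta$ with an insertion of $(-1)^g\lambda_g$. The curves meet $D$ in $n$ points with contact data $\bp=(p_1,\dots,p_n)$ of orders $|p_j|$, and the first $n-1$ of these points are fixed.

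\item \textbf{Holomorphic discs} in $Y$ with boundary on the positive real locus $L=\R_{>0}^2$ of a toric model. The discs touch $D$ at $n$ boundary points, of which the first $n-1$ are fixed. In logarithmic coordinates on $L$, the boundary of a disc encloses a signed area $4\pi^2\kappa$ with $\kappa\in\frac12\Z$. This \emph{index} $\kappa$ is a form of Mikhalkin's quantum index \cite{Mik}. The signed number of discs of index $\kappa$ is denoted
\[
\Disc_{\kappa,\bp,\beta}(Y,L)\in\Z .
\]
\end{itemize}

Throughout, the blown up points and the fixed contact points are real and general, in the sense of Assumption~$\star$ in Section~\ref{sec:discs}.

\subsection{Logarithmic-open correspondence}

\begin{introthm}[Theorem~\ref{thm:main}]\label{thm:A}
For every Looijenga pair and every $n\geq2$ there are finitely many discs, and
\[
\ri^{\,n-2}\prod_{j<n}|p_j|\;\sum_{g\geq0}\hbar^{2g-2+n}\,\LGW_{g,\bp,\beta}(Y|D)=\sum_{\kappa}\Disc_{\kappa,\bp,\beta}(Y,L)\,\re^{\ri\kappa\hbar}.
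\]
In particular the disc counts are independent of the general real data.
\end{introthm}

Equivalently, the genus $g$ invariant is a moment of the areas of a fixed finite set of discs:
\[
\LGW_{g,\bp,\beta}(Y|D)=\frac{(-1)^g}{(2g-2+n)!\,\prod_{j<n}|p_j|}\sum_\kappa\kappa^{2g-2+n}\,\Disc_{\kappa,\bp,\beta}(Y,L).
\]

\subsection{BPS invariants}

Curves with $n=1$ govern the quantum tropical vertex \cite{Bou20}. Their generating series has a pole at $\hbar=0$, so it cannot be a finite sum over discs. It turns out that the genus zero invariant is all that the discs miss.

\begin{introthm}[Theorem~\ref{thm:BPS}]\label{thm:B}
Let $n=1$ and let $\beta$ be primitive, with contact order $w$. Put $c_w=1$ for odd $w$ and $c_w=\cos\frac\hbar2$ for even $w$. Then
\[
\sum_{g\geq0}\hbar^{2g-1}\,\LGW_{g,\bp,\beta}(Y|D)=\frac{c_w}{2\sin\frac\hbar2}\,\LGW_{0,\bp,\beta}(Y|D)-\sum_{\kappa>0}2\sin(\kappa\hbar)\,\Disc_{\kappa,\bp,\beta}(Y,L).
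\]
\end{introthm}

Thus the disc counts are the tail sums of the coefficients of the BPS polynomial.

\subsection{Topological vertex}

Theorem~\ref{thm:A} can be composed with Schuler's correspondence.

\begin{introcor}[Corollary~\ref{cor:vertex}]
The all-genus open invariants of the toric Calabi--Yau threefolds appearing in \cite[Theorem~B]{Sch} are, for every winding profile and up to an explicit factor, area-weighted counts of discs in a surface.
\end{introcor}

\subsection{Strategy}

A disc is given by explicit polynomials, so the count is the Brouwer degree of an explicit map. We evaluate it along the chain
\[
\boxed{\text{discs in }Y}\xrightarrow{\ \S\ref{sec:abelian}\ }\boxed{\begin{array}{c}\text{interior}\\ \text{punctures}\end{array}}\xrightarrow{\ \S\ref{sec:push}\ }\boxed{\begin{array}{c}\text{boundary}\\ \text{punctures}\end{array}}\xrightarrow{\ \S\ref{sec:trop}\ }\boxed{\begin{array}{c}\text{tropical}\\ \text{curves}\end{array}}\xleftarrow{\ \S\ref{sec:log}\ }\boxed{(Y|D)}.
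\]
The first three arrows rest on a compactness statement proved in Section~\ref{sec:compact}. A disc meeting an exceptional curve several times passes repeatedly through one point of the toric model. The point conditions on the toric surface are therefore far from general, and compactness has to be proved in this special position. An inclusion-exclusion argument then produces factors $(-1)^{k-1}/k$, and a cobordism produces factors $1/(q^{k/2}-q^{-k/2})$. For $q=\re^{\ri\hbar}$ their product is, up to a factor $\ri$, the all-genus multiple cover contribution of an exceptional curve.

\subsection{Context \& Prospects}

\subsubsection*{Refined real counts}
The quantum index, and its relation to refined tropical counts on toric surfaces, are due to Mikhalkin \cite{Mik}. Bousseau \cite{Bou19} identified refined tropical counts with higher genus invariants. For toric pairs Theorem~\ref{thm:A} amounts to a combination of these results, and Section~\ref{sec:trop} reproves the version of Mikhalkin's theorem that we need. Blomme \cite{Blo20a,Blo20b} computed real counts on toric surfaces through conjugate pairs of boundary points by tropical methods, and treated toric varieties of higher dimension in \cite{Blo21}. When a boundary puncture is present, Proposition~\ref{prop:push} is a version of his formula with a different proof. Itenberg and Shustin \cite{IS23,IS26} construct refined real invariants in low positive genus and propose a quantum index on non-toric surfaces.

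The idea that quantum scattering should count discs on the positive real locus, weighted by area, appears as a programme in the introduction of Mandel's paper \cite{Man}. To our knowledge, the correspondence for non-toric pairs with arbitrary multiplicities along the exceptional curves is new, as is Theorem~\ref{thm:B}.

\subsubsection*{Logarithmic invariants}
On the logarithmic side we use Bousseau's toric theorem and his degeneration argument \cite{Bou19,Bou20}, which extend \cite{GPS} to higher genus. Related results with descendants are in \cite{KSK}.

\subsubsection*{Limitations}
We do not construct a toric threefold, so the conjecture of \cite{BBvG} in its original form is not addressed. We do not treat interior point insertions. For $n=1$ and imprimitive $\beta$, multiple covers can make the space of discs non-compact, and we prove nothing. Finally, the two sides are compared through tropical curves. A direct geometric comparison would be desirable.

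\section{Statement of the main result}

Let $N=\Z^2$, let $\pair{\cdot}{\cdot}$ be the determinant, and let $|v|$ be the divisibility of $v\in N$. We write $t\mapsto t^v$ for the cocharacter of $T=N\otimes\CC^*$ given by $v$, and $\chi_v$ for the character with $\chi_v(t^{v'})=t^{\pair{v}{v'}}$. If $m$ is primitive, $\chi_m$ is a coordinate on the interior of the toric divisor with ray $\R_{\geq0}m$. We put
\[
q=\re^{\ri\hbar},\qquad [k]=q^{k/2}-q^{-k/2}.
\]
For a family $(v_b)$ and a set of indices $S$ we abbreviate $v_S=\sum_{b\in S}v_b$.

\subsection{Logarithmic Gromov--Witten theory}

A \textbf{Looijenga pair} $(Y|D)$ is a smooth rational projective surface with a singular nodal anticanonical curve. After blowing up nodes of $D$ it has a toric model \cite[Proposition~1.3]{GHK}. Such blowups do not affect logarithmic invariants \cite{AW}, and neither do deformations \cite{GS}. We therefore assume that $Y$ is the blowup of a smooth projective toric surface $\overline Y$ in distinct points $x_i$, $i\in I$, and that $D$ is the strict transform of the toric boundary. The point $x_i$ lies on the toric divisor with primitive generator $m_i$ and has coordinate
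\[
\chi_{m_i}(x_i)=-a_i\in\CC^*.
\]
Its exceptional curve is $E_i$.

Fix $n\geq1$ and non-zero vectors $\bp=(p_1,\dots,p_n)$ in $N$. After refining the fan, each $p_j$ lies on a ray $\rho$, and it prescribes contact order $|p_j|$ with the component $D_\rho$ of $D$. Let $\beta$ be a curve class with
\[
\beta\cdot D_\rho=\sum_{p_j\in\rho}|p_j|,\qquad d_i\coloneqq\beta\cdot E_i\geq0 .
\]
Then $\sum_jp_j+\sum_id_im_i=0$, and $\beta$ is determined by $\bp$ and $d=(d_i)$. The moduli stack of stable logarithmic maps has virtual dimension $g-1+n$, and we set
\[
\LGW_{g,\bp,\beta}(Y|D)=\int_{[\overline M_{g,\bp,\beta}(Y|D)]^{\mathrm{virt}}}(-1)^g\lambda_g\prod_{j<n}\ev_j^*[\mathrm{pt}],
\]
where $[\mathrm{pt}]$ is the class of a point on the relevant component of $D$.

Let $(v_b)_{b\in B}$ be a finite family of non-zero vectors in $N$ with $v_B\neq0$, and let $\mu\in\R^B$ be general. Consider the trivalent rational tropical curves $\Gamma$ in $N_\R$ with a leg of direction $v_b$ on the line $\pair{v_b}{\cdot}=\mu_b$ for every $b$, and one further leg of direction $-v_B$. The multiplicity $m_V$ of a vertex is the absolute value of the determinant of two of its edge vectors. Put
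\[
\sT\big((v_b)_{b\in B}\big)=\sum_\Gamma\prod_V[m_V],
\]
with $\sT=1$ if $|B|=1$.

\begin{thm}[{\cite[Theorem~6]{Bou19}}]\label{thm:Bousseau}
If $(Y|D)$ is toric and $n\geq2$, then
\[
\ri^{\,n-2}\prod_{j<n}|p_j|\sum_{g\geq0}\hbar^{2g-2+n}\,\LGW_{g,\bp,\beta}(Y|D)=\sT(p_1,\dots,p_{n-1}).
\]
In particular $\sT$ does not depend on $\mu$.
\end{thm}

For $n=2$ this says that a totally ramified $k$-fold cover of a curve with trivial normal bundle contributes $1/k$ in genus zero and nothing in higher genus, as $\lambda_g^2=0$.

\subsection{Holomorphic discs}\label{sec:discs}

For $j<n$ let $x_j'$ be the point with coordinate $a'_j$ on the component of $D$ belonging to $p_j$.

\begin{assumption}
The numbers $a_i$ and $a'_j$ are real and positive, and their logarithms are linearly independent over $\Q$. If $n=1$, the class $\beta$ (equivalently, the vector $d$) is primitive.
\end{assumption}

Then $Y$ is defined over $\R$, and $L=N\otimes\R_{>0}$ is a connected component of the real locus of $Y\setminus D$. Let $\HH$ be the upper half plane and $\overline\HH=\HH\cup\R$.

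\begin{defn}
A \textbf{disc} of type $(\bp,\beta)$ is a holomorphic map $f\colon\overline\HH\cup\{\infty\}\to Y$ with distinct marked boundary points $s_1,\dots,s_n$, in any cyclic order, such that
\begin{itemize}
\item $f^*D_\rho=\sum_{p_j\in\rho}2|p_j|\,s_j$ for every $\rho$, and $f(s_j)=x_j'$ for $j<n$;
\item all other boundary points are mapped to $L$;
\item $f$ meets $E_i$ with total multiplicity $d_i$.
\end{itemize}
Discs are taken up to automorphisms of the domain.
\end{defn}

The contact orders are even because the boundary returns to $L$ after touching $D$.

\subsubsection{Equations}
Put $s_n=\infty$ and fix $u\in N_\Q$ with $\pair{u}{p_n}=1$. By Schwarz reflection a disc is one half of a real rational curve of class $2\beta$. Reading off zeros and poles gives
\begin{equation}\label{eq:normal}
f(t)=\re^{\eta u}\prod_{j<n}(t-s_j)^{2p_j}\prod_{i\in I}\big(P_i(t)\overline P_i(t)\big)^{m_i},\qquad\eta\in\R,
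\end{equation}
where $P_i$ is monic of degree $d_i$ with all roots in $\HH$. Here we have rescaled $t$ to bring the leading coefficient into the form $\re^{\eta u}$. This can be done in exactly one way, since $t\mapsto\lambda t$ multiplies that coefficient by $\lambda^{-2p_n}$. We remove translations by requiring the vanishing of
\[
\gamma=\sum_{j<n}|p_j|s_j+\sum_i\sum_{P_i(\zeta)=0}\Real\zeta ,
\]
where roots are counted with multiplicity.

Let $\mathcal P\subset\R^n\times\prod_i\CC^{d_i}$ be the open set of all $(s_1,\dots,s_{n-1},\eta,(P_i))$ in which any two of the $s_j$ and the roots are distinct whenever their exponent vectors are not parallel. Define
\[
\cF=\Big(\big(a_j'-(\chi_{p_j/|p_j|}\circ f)(s_j)\big)_{j<n},\ \gamma,\ \big((a_i+\chi_{m_i}\circ f)\bmod P_i\big)_{i\in I}\Big)\colon\ \mathcal P\longrightarrow\R^n\times\prod_i\CC^{d_i},
\]
identifying $\CC[t]/P_i$ with the polynomials of degree less than $d_i$.

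The discs are exactly the zeros of $\cF$. Indeed, let $z$ be a local equation of the toric boundary at $x_i$. Then $z$ and $(a_i+\chi_{m_i})/z$ are coordinates near $E_i\setminus D$. So $f$ sends a $k$-fold root of $P_i$ to $E_i\setminus D$ precisely if $a_i+\chi_{m_i}\circ f$ vanishes there to order at least $k$. Moreover, at a zero of $\cF$ the $s_j$ are distinct and the $P_i$ are coprime, since a coincidence would give a relation forbidden by Assumption~$\star$.

\subsubsection{Area}
We will need slightly more general maps. Let $v_b=k_bm_b$, $b\in B$, be finitely many vectors with $m_b$ primitive, $k_b\geq1$ and $v_B=-p_n$. Put
\[
\overline\cC_B=\big\{(\zeta,\eta)\in\overline\HH^B\times\R\ :\ \zeta_b\neq\zeta_c\text{ whenever }\pair{v_b}{v_c}\neq0\big\}.
\]
To a point of $\overline\cC_B$ we attach the map $f(t)=\re^{\eta u}\prod_b((t-\zeta_b)(t-\bar\zeta_b))^{v_b}$ and the numbers
\begin{equation}\label{eq:ev}
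\ev_b=(\chi_{m_b}\circ f)(\zeta_b)=\re^{\eta\pair{m_b}{u}}\prod_{c\in B}\big((\zeta_b-\zeta_c)(\zeta_b-\bar\zeta_c)\big)^{\pair{m_b}{v_c}},\qquad\gamma=\sum_bk_b\Real\zeta_b .
\end{equation}
Terms with vanishing determinant are omitted here and below. Note that $\ev_b>0$ whenever $\zeta_b$ is real.

The boundary curve $x(t)=\log f(t)$, $t\in\R$, lies in $N_\R$. The signed area it encloses is the principal value integral $\frac12\int_\R\pair{x}{dx}$. The \textbf{index} $\kappa$ is this area divided by $4\pi^2$.

\begin{lem}\label{lem:area}
With arguments taken in $[0,\pi]$, and for any ordering of $B$,
\begin{equation}\label{eq:area}
\kappa=\frac1{2\pi}\sum_{b,c\in B}\pair{v_b}{v_c}\arg(\zeta_b-\bar\zeta_c),\qquad\quad
\prod_{b\in B}\ev_b^{k_b}=\re^{\eta+2\pi\ri\kappa}\prod_{b<c}(-1)^{\pair{v_b}{v_c}}.
\end{equation}
In particular $\kappa$ is continuous on $\overline\cC_B$, and $\kappa\in\frac12\Z$ when all $\ev_b$ are real.
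\end{lem}

\begin{proof}
We have $x=\eta u+\sum_bv_b\ell_b$ with $\ell_b=2\Real\log(t-\bar\zeta_b)$. The constant term contributes nothing to the area. Integrate $\log(t-\bar\zeta_b)\big(\frac1{t-\zeta_c}+\frac1{t-\bar\zeta_c}\big)$ around the upper half disc of radius $R$. The pole contributes $2\pi\ri\log(\zeta_c-\bar\zeta_b)$; for real $\zeta_c$ this is a half residue. The arc contributes $2\pi\ri\log R-\pi^2+o(1)$. Taking real parts gives
\[
\int_\R\ell_b\,d\ell_c=2\pi^2-4\pi\arg(\zeta_c-\bar\zeta_b)=4\pi\arg(\zeta_b-\bar\zeta_c)-2\pi^2 .
\]
The constant cancels by antisymmetry, which proves the first formula. For the second, multiply the expressions \eqref{eq:ev} and pair the term $(b,c)$ with the term $(c,b)$. Then use $|\zeta_b-\bar\zeta_c|=|\zeta_c-\bar\zeta_b|$ and $\pair{v_B}{u}=1$.
\end{proof}

\subsubsection{The invariants}
We call $\kappa\in\frac12\Z$ \textbf{admissible} if $n\geq2$ or $\kappa>0$.

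\begin{lem}\label{lem:finite}
There are finitely many discs of admissible index.
\end{lem}

\begin{proof}
With $\re^\eta$ as a coordinate, the zero set of $\cF$ is semialgebraic, and $\kappa$ is locally constant on it. So it suffices to show that an analytic arc $f_\tau$ of discs of admissible index is constant.

The invariant two-form $\omega$ of $T$ extends to a non-degenerate form on $Y\setminus D$. The rational one-form $\omega(\partial_\tau f_\tau,df_\tau)$ on $\PP^1$ has at most simple poles, located at the marked points. Its residue at $s_j$ is proportional to $\partial_\tau\log\chi_{p_j}(f_\tau(s_j))$, which vanishes for $j<n$. Hence the form is zero, and all $f_\tau$ cover the normalisation of one curve.

The marked points have distinct images. Indeed, by \eqref{eq:area} we have $\chi_{p_n}(f(\infty))=\re^{-\eta}=\prod_i a_i^{-d_i}\prod_{j<n}(a_j')^{-|p_j|}$, so $f(\infty)\neq x_j'$ by Assumption~$\star$. Thus the covers are totally ramified at every marked point. If $n\geq2$, they are therefore all isomorphic. If $n=1$, their degree divides $2\beta$ and so is at most two. In degree two the deck transformation is $t\mapsto\nu-t$ with $\nu$ real. The boundary then retraces itself and $\kappa=0$, which is excluded.

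In all cases $f_\tau(t)=f_0(\lambda t+\nu)$ for some $\lambda,\nu\in\CC$. The normal form \eqref{eq:normal} forces $\lambda^{2|p_n|}=1$, and $\gamma=0$ forces $\nu=0$. So the arc is constant.
\end{proof}

\begin{defn}
For admissible $\kappa$, let $\Disc_{\kappa,\bp,\beta}(Y,L)$ be the sum of the local Brouwer degrees of $\cF$ at the discs of index $\kappa$.
\end{defn}

A regular disc thus counts with the sign of the Jacobian of $\cF$.

\subsection{Statement of the main correspondence}

\begin{thm}\label{thm:main}
Under Assumption~$\star$ the series
\begin{equation}\label{eq:series}
\ri^{\,n-2}\prod_{j<n}|p_j|\sum_{g\geq0}\hbar^{2g-2+n}\,\LGW_{g,\bp,\beta}(Y|D)
\end{equation}
is a rational function of $q^{1/2}$. For every admissible $\kappa$, the coefficient of $q^\kappa$ in its expansion at $q=\infty$ is $\Disc_{\kappa,\bp,\beta}(Y,L)$.
\end{thm}

We write $\bk\vdash d$ for a choice of a partition of each $d_i$, and $\Aut\bk$ for the group permuting equal parts within each partition. Let $v_\bk$ be the family consisting of $p_1,\dots,p_{n-1}$ and of a vector $km_i$ for every part $k$ of $d_i$. Define
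\begin{equation}\label{eq:F}
F(q)=\sum_{\bk\vdash d}\frac{\sT(v_\bk)}{|\Aut\bk|}\prod_{k\in\bk}\frac{(-1)^{k-1}}{k\,[k]} .
\end{equation}

\begin{prop}\label{prop:open}
For admissible $\kappa$, the number $\Disc_{\kappa,\bp,\beta}(Y,L)$ is the coefficient of $q^\kappa$ in the expansion of $F$ at $q=\infty$.
\end{prop}

\begin{prop}\label{prop:log}
The series \eqref{eq:series} equals $F(\re^{\ri\hbar})$.
\end{prop}

Theorem~\ref{thm:main} is the combination of these two propositions. The first is proved in Sections~\ref{sec:compact}--\ref{sec:trop} and the second in Section~\ref{sec:log}. For $n\geq2$ every $\kappa$ is admissible, so Theorem~\ref{thm:A} follows using Lemma~\ref{lem:finite}.

\section{Step I: compactness}\label{sec:compact}

\subsection{Generic moments}

Keep the notation \eqref{eq:ev}. Let $\widetilde B=B\sqcup\overline B$ contain a second copy $\bar b$ of each $b$, with $v_{\bar b}=v_b$ and $\zeta_{\bar b}=\bar\zeta_b$. The \textbf{moments} of a point of $\overline\cC_B$ are $\Phi_b=\Phi_{\bar b}=-k_b\log|\ev_b|$. For every $b\in\widetilde B$ we have
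\begin{equation}\label{eq:moment}
\Phi_b=-\eta\pair{v_b}{u}-\sum_{c\in\widetilde B}\pair{v_b}{v_c}\log|\zeta_b-\zeta_c| ,
\end{equation}
and $\sum_{b\in B}\Phi_b=-\eta$ by \eqref{eq:area}.

\begin{defn}
A vector $\mu\in\R^B$, extended by $\mu_{\bar b}=\mu_b$, is \textbf{generic} if for all non-empty $S,S'\subset\widetilde B$:
\begin{enumerate}
\item[(G1)] $v_S=0$ implies $\mu_S\neq0$;
\item[(G2)] if $v_S\neq0$ and $(v_{S'},\mu_{S'})=\lambda(v_S,\mu_S)$, then $\lambda>0$;
\item[(G3)] if $S\subsetneq B$, then $(v_S,\mu_S)$ is not a multiple of $(v_B,\mu_B)$.
\end{enumerate}
\end{defn}

The generic vectors form the complement of finitely many linear subspaces. It is essential that $(v_b,\mu_b)=(v_c,\mu_c)$ is allowed for $b\neq c$.

\begin{prop}\label{prop:compact}
Consider a sequence in $\overline\cC_B$ with $\gamma=0$ whose moments converge to a generic $\mu$. Suppose that some $\zeta_b$ is real throughout, or that $\kappa$ stays bounded away from zero. Then a subsequence converges in $\overline\cC_B$.
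\end{prop}

\begin{proof}
The coordinate $\eta$ converges to $-\mu_B$. We organise the points into a tree of screens as in \cite{FM}. Pass to a subsequence along which each distance $|\zeta_b-\zeta_c|$, for $b,c\in\widetilde B$, is always zero or never zero, and all ratios of non-zero distances converge in $[0,\infty]$.

Define \emph{clusters} recursively. The set $\widetilde B$ is a cluster, called the root. A cluster of diameter zero is a \emph{leaf}. A cluster $V$ of diameter $\delta_V>0$ is a \emph{vertex}, and its \emph{children} are the classes of the relation $|\zeta_b-\zeta_c|/\delta_V\to0$ on $V$. A vertex has at least two children, and conjugation permutes the clusters. The vectors $v_b$ in a leaf are parallel, by the definition of $\overline\cC_B$.

If the root is a leaf, then \eqref{eq:moment} shows that all $(v_b,\mu_b)$ are proportional. So $|B|=1$ by (G3), and $\zeta=0$. From now on assume that the root is a vertex.

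For a vertex $V$ put
\[
x_V=-\sum_{c\in\widetilde B}v_c\log\delta_{V\vee c}\in N_\R,
\]
where $V\vee c$ is the smallest cluster containing $V$ and $c$. If a vertex $W$ is a child of $V$, then
\begin{equation}\label{eq:edge}
x_W-x_V=v_W\log(\delta_V/\delta_W),\qquad\log(\delta_V/\delta_W)\to\infty .
\end{equation}
Let $S$ be a child of $V$, and let $\zeta_S$ be any of its points. Sum \eqref{eq:moment} over $b\in S$. The terms with $c\in S$ cancel, and we get
\begin{equation}\label{eq:cluster}
\mu_S=\Big\langle v_S,\,-\eta u-\sum_{c\notin S}v_c\log|\zeta_S-\zeta_c|\Big\rangle+o(1)=\pair{v_S}{x_V}+O(1).
\end{equation}
By the first equality and (G1), we have $v_S\neq0$.

Call $V$ \emph{flat} if the vectors $v_S$ of its children are parallel. We record two facts.
\begin{enumerate}
\item[(a)] If $V$ is not flat, then $x_V$ is bounded. This follows by applying \eqref{eq:cluster} to two children with independent vectors.
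\item[(b)] If $V$ is flat, then $(v_S,\mu_S)$ is a positive multiple of $(v_V,\mu_V)$ for every child $S$. Indeed, each sibling of $S$ contributes $o(1)$ to \eqref{eq:cluster}. So $\mu_S=\pair{v_S}{y}+o(1)$ with $y=-\eta u-\sum_{c\notin V}v_c\log|\zeta_V-\zeta_c|$ independent of $S$. The pairs $(v_S,\mu_S)$ are therefore proportional, and (G2) applies.
\end{enumerate}

Suppose the root is flat, and let $S$ be a child of it. The set $S\cup\overline S$ is a union of children and is the double of a subset of $B$. By (b) and (G3) it equals $\widetilde B$. So the root has exactly two children, and conjugation exchanges them. Then no $\zeta_b$ is real. Moreover the points of one child are much closer to each other than to the real axis. Hence $\arg(\zeta_b-\bar\zeta_c)\to\pi/2$ for all $b,c\in B$, and $\kappa\to0$ by \eqref{eq:area}. This contradicts the hypothesis.

So the root is not flat, and $x_{\widetilde B}=-2v_B\log\delta_{\widetilde B}$ is bounded by (a). As $v_B\neq0$, the diameter of the configuration is bounded above and away from zero. As $\gamma=0$, all points remain bounded.

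Suppose some other vertex $W$ is not flat, and choose it maximal under inclusion. All vertices strictly between $W$ and the root are flat, so by (b) their vectors are positive multiples of $v_W\neq0$. By \eqref{eq:edge} the difference $x_W-x_{\widetilde B}$ is unbounded, contradicting (a).

Thus every vertex other than the root is flat. It follows that the $v_b$ within a child of the root are all parallel. Two points with $\pair{v_b}{v_c}\neq0$ therefore lie in different children of the root, and their distance stays bounded away from zero.
\end{proof}

\subsection{Punctured discs}

\begin{defn}
A \textbf{puncture datum} $\Sigma$ consists of vectors $(v_b)_{b\in B}$ as above, a decomposition $B=B^\partial\sqcup B^\circ$ into boundary and interior punctures, and numbers $a_b>0$ such that $\mu_b=-k_b\log a_b$ is generic.
\end{defn}

Let $\cC_\Sigma\subset\overline\cC_B$ be the manifold on which $\zeta_b\in\R$ for $b\in B^\partial$ and $\zeta_b\in\HH$ for $b\in B^\circ$. Define
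\[
\cF_\Sigma=\big((a_b-\ev_b)_{b\in B^\partial},\ \gamma,\ (a_b+\ev_b)_{b\in B^\circ}\big)\colon\ \cC_\Sigma\longrightarrow\R^{B^\partial}\times\R\times\CC^{B^\circ}.
\]
Orientations are fixed by matching the $b$th equation with the variable $\zeta_b$, and $\gamma$ with $\eta$.

Suppose that $B^\partial\neq\emptyset$ or $\kappa>0$. Then the zeros of $\cF_\Sigma$ of index $\kappa$ form a compact set. This follows from Proposition~\ref{prop:compact}, because a point with $\ev_b=-a_b$ cannot converge to the real axis. The set is also open in the zero locus. We let $\sN_\kappa(\Sigma)$ be the Brouwer degree of $\cF_\Sigma$ on a small neighbourhood of it. If $B^\partial\neq\emptyset$, the whole zero locus is compact, and
\[
\sN(\Sigma)=\sum_\kappa\sN_\kappa(\Sigma)\,q^\kappa
\]
is a Laurent polynomial.

For $\bk\vdash d$ let $\Sigma_\bk$ have a boundary puncture with data $(p_j,a'_j)$ for every $j<n$, and an interior puncture with data $(km_i,a_i)$ for every part $k$ of $d_i$.

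\begin{lem}
$\Sigma_\bk$ is a puncture datum.
\end{lem}

\begin{proof}
For $S\subset\widetilde B$ let $e_S$ be the vector recording, for each label $i$ or $j$, the sum of the $k_b$ over the elements of $S$ with that label. By Assumption~$\star$, the number $\mu_S$ is an injective $\Q$-linear function of $e_S$. For non-empty $S$ the vector $e_S$ is non-zero with non-negative entries. This gives (G1) and (G2), the factor $\lambda$ being rational. If (G3) failed, then $e_S=\lambda e_B$ with $0<\lambda<1$. For $n\geq2$ this is impossible because the label $j=1$ occurs only once in $B$. For $n=1$ it is impossible because $d$ is primitive.
\end{proof}

\section{Step II: from exceptional curves to interior punctures}\label{sec:abelian}

The following is a real counterpart of the degeneration formula of \cite{GPS}.

\begin{prop}\label{prop:abelian}
For admissible $\kappa$ we have
\[
\Disc_{\kappa,\bp,\beta}(Y,L)=\sum_{\bk\vdash d}\frac{\sN_\kappa(\Sigma_\bk)}{|\Aut\bk|}\prod_{k\in\bk}\frac{(-1)^{k-1}}k .
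\]
\end{prop}

\begin{proof}
Let $\Sigma_{\mathbf 1}$ be the datum in which all parts equal one, and put $X=\cC_{\Sigma_{\mathbf 1}}$. The group $G=\prod_iS_{d_i}$ acts on $X$ by permuting interior punctures, with quotient $\mathcal P$. If $\sigma\in G$ has cycle type $\bk$, its fixed locus $X^\sigma$ is $\cC_{\Sigma_\bk}$. On this locus $\cF_{\Sigma_{\mathbf 1}}$ restricts to $\cF_{\Sigma_\bk}$, with repeated equations, and the indices agree.

Choose a relatively compact $G$-invariant open neighbourhood $U\subset X$ of the zeros of $\cF_{\Sigma_{\mathbf 1}}$ of index $\kappa$, whose closure contains no other zero. Ordering the roots of a disc gives a zero of $\cF_{\Sigma_{\mathbf 1}}$. So all degrees in the statement can be computed on $U/G$ and on the sets $U^\sigma$.

We perturb all systems at once. Add small constants to the real equations, and replace $a_i+\chi_{m_i}\circ f$ by
\[
g_i=a_i+\chi_{m_i}\circ f-\epsilon_i,
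\]
where $\epsilon_i\in\CC[t]$ is small and of degree less than $d_i$. This does not change the degrees.

Stratify $U$ according to which roots of each $P_i$ coincide. On a stratum we impose one equation $g_i(\zeta)=0$ for each distinct root $\zeta$ of $P_i$, so there are as many equations as variables. The values of $\epsilon_i$ at these roots can be prescribed arbitrarily. If $P_i$ has a multiple root, the derivative of $\epsilon_i$ at that root can be prescribed as well. By parametric transversality, a general perturbation has two properties:
\begin{enumerate}
\item[(i)] every solution is non-degenerate within its stratum;
\item[(ii)] at every solution, $g_i'(\zeta)\neq0$ for each multiple root $\zeta$ of $P_i$.
\end{enumerate}
Write $\epsilon(z)=\pm1$ for the sign of a solution $z\in U$ within its stratum.

Let $z$ be a solution fixed by $\sigma$. We claim that $z$ is a non-degenerate solution on $X^\sigma$, with the same sign $\epsilon(z)$. The tangent space of $X^\sigma$ is the direct sum of the tangent space of the stratum and a complex vector space $K$. Here $K$ consists of the variations $(\dot\zeta_b)$ with $\sum k_b\dot\zeta_b=0$ over each group of coinciding roots of one $P_i$. The target splits in the same way, and the differential maps the first summand to the first summand. Along $K$, both $f$ and $\gamma$ are constant to first order. So the differential maps $K$ to itself by $\dot\zeta_b\mapsto g_i'(\zeta_b)\dot\zeta_b$. By (ii) this is a complex linear automorphism, which proves the claim.

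Writing $\bk(\sigma)$ for the cycle type, we obtain
\[
\sum_{\sigma\in G}\sgn(\sigma)\,\sN_\kappa(\Sigma_{\bk(\sigma)})=\sum_z\epsilon(z)\sum_{\sigma z=z}\sgn(\sigma).
\]
The inner sum vanishes unless every $P_i$ has simple roots, in which case it is one. By (ii), these are exactly the solutions for which $g_i\equiv0\bmod P_i$ for all $i$. Near such a solution the roots are holomorphic coordinates, and evaluation at the roots is a complex linear isomorphism $\CC[t]/P_i\cong\CC^{d_i}$. So $\epsilon(z)$ is also the sign of the perturbed map $\cF$, and the right-hand side equals $|G|\cdot\Disc_{\kappa,\bp,\beta}(Y,L)$. Finally, $G$ has $|G|/(|\Aut\bk|\prod k)$ elements of cycle type $\bk$, each of sign $\prod(-1)^{k-1}$.
\end{proof}

\section{Step III: moving interior punctures to the boundary}\label{sec:push}

\begin{prop}\label{prop:push}
Let $\Sigma$ be a puncture datum, let $b\in B^\circ$, and put $k=k_b$. Let $\Sigma'$ be obtained by declaring $b$ a boundary puncture. If $B^\partial\neq\emptyset$ or $\kappa_0>0$, then
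\[
\sN_{\kappa_0}(\Sigma)=\sum_{l\geq0}\sN_{\kappa_0+k(l+\frac12)}(\Sigma').
\]
In other words, $\sN_{\kappa_0}(\Sigma)$ is the coefficient of $q^{\kappa_0}$ in the expansion of $\sN(\Sigma')/[k]$ at $q=\infty$.
\end{prop}

\begin{proof}
We let the phase of $\ev_b$ vary. The union $M=\cC_\Sigma\cup\cC_{\Sigma'}$ is a manifold with boundary $\cC_{\Sigma'}$. Let $\mathcal G$ be the system on $M$ obtained from $\cF_\Sigma$ by replacing the complex equation $a_b+\ev_b$ with the real equation $\log|\ev_b|-\log a_b$. Let $\cW$ be its zero locus.

On $\cW$ all phases other than that of $\ev_b$ are fixed. By \eqref{eq:area} the function
\[
\vartheta=-\re^{-2\pi\ri(\kappa-\kappa_0)/k}\,\ev_b/|\ev_b|
\]
has constant $k$th power on $\cW$, so it takes finitely many values there. Put
\[
\cW_0=\{z\in\cW:\ \vartheta(z)=1,\ \kappa(z)\geq\kappa_0\}.
\]
This set is compact by Proposition~\ref{prop:compact}. Its points with $\kappa=\kappa_0$ are exactly the zeros of $\cF_\Sigma$ of index $\kappa_0$. Since $\ev_b>0$ on $\partial M$, its points on $\partial M$ are exactly the zeros of $\cF_{\Sigma'}$ with index in $\kappa_0+k(\frac12+\Z_{\geq0})$.

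Choose a relatively compact neighbourhood $U$ of $\cW_0$ on whose closure $\vartheta$ is close to $1$. Then
\[
\theta=\pi+\tfrac{2\pi}k(\kappa-\kappa_0)+\operatorname{Arg}\vartheta
\]
is a continuous, hence smooth, branch of $\arg\ev_b$ on $\overline U$. Moreover $\cW_0=\overline U\cap\cW\cap\{\theta\geq\pi\}$. By Sard's theorem there are values $(y,\theta_0)$ arbitrarily close to $(0,\pi)$ for which $U\cap\{\mathcal G=y,\ \theta\geq\theta_0\}$ is a compact one-dimensional manifold, cut out transversally and transverse to $\partial M$ and to $\{\theta=\theta_0\}$.

For a one-form $\alpha$, let $J(\alpha)$ be the determinant of $d\mathcal G$ with the row $\alpha$ inserted directly after $d\log|\ev_b|$. We orient the curve so that $\alpha$ is positive on it exactly when $J(\alpha)>0$.

At an end with $\theta=\theta_0$, the sign of $J(d\theta)$ is the sign with which the point counts in $\sN_{\kappa_0}(\Sigma)$. So it counts positively exactly when it is an initial point.

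At an end on $\partial M$, take $\alpha=d\operatorname{Im}\zeta_b$. Then $J(\alpha)$ is the Jacobian of $\mathcal G|_{\partial M}$. Its sign is opposite to that of the Jacobian of $\cF_{\Sigma'}$, because $a_b-\ev_b$ decreases with $\log\ev_b$. So the point counts positively for $\Sigma'$ exactly when it is a terminal point.

Initial and terminal points are equal in number, and the formula follows.
\end{proof}

\section{Step IV: boundary punctures only}\label{sec:trop}

\begin{prop}\label{prop:trop}
If $B^\circ=\emptyset$, then $\sN(\Sigma)=\sT((v_b)_{b\in B})$.
\end{prop}

\begin{proof}
Replacing $a_b-\ev_b$ by $\Phi_b-\mu_b$ does not change any degree. The sum of these equations is $-\eta-\mu_B$, and $\gamma$ increases under simultaneous translation of the points. With respect to this translation and $\eta$, the two equations have Jacobian matrix $\begin{psmallmatrix}0&-1\\ \sum k_b&0\end{psmallmatrix}$, of positive determinant. We may thus eliminate them. If $|B|=1$, we are done. In general we are left with the equations
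\[
\phi_b(\zeta)\coloneqq-2\sum_{c\in B}\pair{v_b}{v_c}\log|\zeta_b-\zeta_c|=\theta_b,\qquad\theta_b=\mu_b-\mu_B\pair{v_b}{u}.
\]
Here $\zeta$ ranges over an open subset of $\R^B/\R(1,\dots,1)$, and $\phi$ takes values in the dual space $\{\sum_b\phi_b=0\}$. The two spaces carry dual orientations.

The index is locally constant on $\cC_\Sigma$. By Proposition~\ref{prop:compact}, $\sN(\Sigma)$ is unchanged when $\mu$ moves through generic vectors. After a small perturbation and a large dilation, $\theta$ is as far as we like from any given finite union of hyperplanes. After a further small perturbation no solution has two coinciding points. So we may count separately for each ordering of the points.

Fix an ordering, and use the coordinates $h_l=-2\log(\text{$l$th gap})$ on $\R^{|B|-1}$. Up to a bounded error, $-2\log|\zeta_b-\zeta_c|$ is the minimum of the $h_l$ over the gaps between $b$ and $c$. Hence $\phi$ is within a bounded distance $C$ of a piecewise linear map $\phi^{\mathrm{trop}}$. It is linear on cones indexed by the planar rooted binary trees with the given ordered leaves. The vertices $V$ of such a tree correspond to the gaps, and the cone is given by requiring $h_V$ to increase away from the root. On it,
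\[
\phi^{\mathrm{trop}}_b=\sum_c\pair{v_b}{v_c}\,h_{b\vee c},
\]
where $b\vee c$ is the lowest common ancestor.

The images of the proper faces, and of the cones on which $\phi^{\mathrm{trop}}$ is singular, lie in finitely many hyperplanes. Take $\theta$ at distance greater than $C$ from them. Then the closed ball of radius $C$ about $\theta$ has compact preimage under $\phi^{\mathrm{trop}}$. The straight line homotopy shows that $\phi$ and $\phi^{\mathrm{trop}}$ have the same degree over $\theta$.

Next we compute the sign on a cone. Let $A(V)$ and $A'(V)$ be the sets of leaves to the left and to the right below $V$. The indicator vectors of the $A'(V)$ form a basis of $\R^B/\R(1,\dots,1)$. Translating $A'(V)$ enlarges the gap $V$ and shrinks at most one other gap, which is an ancestor of $V$. So this basis has the orientation given by the gaps. The dual coordinates on the target are
\[
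\sum_{b\in A'(V)}\phi_b^{\mathrm{trop}}=-\pair{v_{A(V)}}{v_{A'(V)}}\,h_V+(\text{terms in ancestors of }V).
\]
This system is triangular, and $h_V$ decreases with the gap. So the sign is $\prod_V\sgn\pair{v_{A(V)}}{v_{A'(V)}}$. By \eqref{eq:area} the index is
\[
\kappa=\frac12\sum_{\zeta_b<\zeta_c}\pair{v_b}{v_c}=\frac12\sum_V\pair{v_{A(V)}}{v_{A'(V)}}.
\]

Finally, place the vertex $V$ at $\mu_Bu+\sum_cv_ch_{V\vee c}\in N_\R$. The edge from $V$ to a child $W$ is then $(h_W-h_V)v_W$, where $v_W$ is the sum over the leaves below $W$. The equation $\phi_b^{\mathrm{trop}}=\theta_b$ says that the leg $b$ lies on the line $\pair{v_b}{\cdot}=\mu_b$. Conversely, the root of a tropical curve with these legs lies on the line $\pair{v_B}{\cdot}=\mu_B$, so the curve arises from a unique $h$.

Hence the solutions, taken over all orderings, are the tropical curves in the definition of $\sT$ together with a choice of left and right at every vertex. The two choices at $V$ contribute $q^{m_V/2}$ and $-q^{-m_V/2}$. Summing over all choices gives $\prod_V[m_V]$.
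\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:open}]
Apply Proposition~\ref{prop:push} to the interior punctures of $\Sigma_\bk$ one after another. The first application is allowed because $\kappa$ is admissible. After it there is a boundary puncture, so all indices are allowed. By Proposition~\ref{prop:trop}, $\sN_\kappa(\Sigma_\bk)$ is the coefficient of $q^\kappa$ in the expansion of $\sT(v_\bk)/\prod_{k\in\bk}[k]$ at $q=\infty$. Now insert this into Proposition~\ref{prop:abelian}.
\end{proof}

\section{Step V: the logarithmic side}\label{sec:log}

For $n=1$, Proposition~\ref{prop:log} is the degeneration formula of \cite[Section~5]{Bou20} combined with Theorem~\ref{thm:Bousseau}. We therefore assume $n\geq2$. We use the same degeneration and the same gluing results. What has to be checked is that the additional fixed markings produce no new tropical types.

\subsection{Degeneration}

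Refine the fan so that the toric divisors $\overline D_\rho$ containing points $x_i$ are pairwise disjoint. Degenerate $\overline Y$ to the normal cone of their union, and blow up the strict transforms of the sections $x_i\times\mathbb A^1$. The general fibre is $Y$. The special fibre is $Y_0=\overline Y\cup\bigcup_\rho Z_\rho$, where $Z_\rho$ is a ruled surface over $\overline D_\rho$, blown up at the points of its infinity section lying over the $x_i$. We represent the point conditions by the strict transforms of $x_j'\times\mathbb A^1$. The tropicalisation of $Y_0$ is a subdivision of $N_\R$, with one vertex at the origin and one on each of these rays $\rho$.

We use the following results.
\begin{itemize}
\item The invariant is a sum over rigid tropical types \cite[Theorem~5.4]{ACGS}. The class $\lambda_g$ vanishes on families of curves whose dual graph has a cycle, so only domains of compact type matter.
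\item For maps meeting no corner of $\overline Y$ or of the $Z_\rho$, the usual gluing formula holds; see \cite{KLR}, \cite[Section~7]{Bou19} and \cite[Section~5]{Bou20}. A type contributes the diagonal pullback of its vertex classes, multiplied by its edge weights and divided by the order of its automorphism group.
\item Let $C_i\subset Z_\rho$ be the strict transform of the fibre over $x_i$. Curves of class $kC_i$ with a single contact point have generating series
\begin{equation}\label{eq:cap}
\sum_g\hbar^{2g-1}\int(-1)^g\lambda_g=\frac{(-1)^{k-1}}{2k\sin\frac{k\hbar}2};
\end{equation}
see \cite[Section~5]{Bou20}.
\end{itemize}

\subsection{Star shaped graphs}

\begin{lem}\label{lem:star}
Let $f$ be a stable logarithmic map to $Y_0$ with domain of compact type which satisfies the point conditions. Then $f$ meets no corner. Every rigid type marking $f$ is a star with one vertex at the origin. Each outer vertex either has class $kC_i$ and no marking, or is a totally ramified cover of a smooth fibre and carries exactly one marking.
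\end{lem}

\begin{proof}
Take a tropical curve associated with $f$; it is a tree. The outgoing vectors at a vertex $V$ sum to $-\sum_i(\beta_V\cdot E_i)m_i$, where $\beta_V$ is the class of the component. If $\beta_V\cdot E_i\neq0$, then $V$ lies on $\R_{\geq0}m_i$. The point conditions force the leg $j$ to lie on $\R_{\geq0}p_j$ for $j<n$.

Along an edge with vector $v$, the quantity $\pair{v}{x}$ is constant in the position $x$. By the previous paragraph these quantities sum to zero at each vertex and vanish on the legs $j<n$. Induction towards the leg $n$ shows that they vanish on every edge. So each connected component of the part of the tree away from the origin lies on a half line through the origin. Summing the balancing conditions over such a component shows that it contains a leg or a vertex with $\beta_V\cdot E_i\neq0$. Hence the half line is a ray of the fan. Thus $f$ meets no corner. Moreover, every irreducible component of the domain either meets the dense torus of $\overline Y$, or projects to a single point in the interior of a toric divisor.

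Call the maximal connected unions of components of the first kind \emph{main pieces}, and those of the second kind \emph{fibre pieces}. They form a bipartite tree, which we root at the marking $n$. By balancing, a fibre piece not containing the marking $n$ contains a marking $j<n$ or meets some $E_i$. It therefore lies over $x_j'$ or $x_i$.

Let $M$ be a main piece whose parent is a fibre piece $Z$. Let $z$ be the coordinate of the point below $Z$, and let $k>0$ be the contact order at the node between them. All other contact points of $M$ lie at the $x_i$ and $x_j'$; let $e_i,e_j'\geq0$ be their total orders. Weil reciprocity on the components of $M$ gives
\begin{equation}\label{eq:Weil}
|z|^k\prod_ia_i^{e_i}\prod_{j<n}(a_j')^{e_j'}=1 .
\end{equation}
By Assumption~$\star$, $Z$ lies over none of the $x_i$ or $x_j'$. So $Z$ is the root and carries only the marking $n$. If $Z$ had several children, \eqref{eq:Weil} would make their vectors $(e,e')$ proportional. This is impossible, because $e_1'\neq0$ for exactly one of them. The domain is also not a single fibre piece: it would lie over $x_1'$, so $d=0$ and all $p_j$ would lie on one ray, contradicting balancing.

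So there is exactly one main piece, and every fibre piece is attached to it at one node. In a rigid type all vertices lie at vertices of the subdivision, since any other vertex could slide along its ray. By balancing, a vertex at the origin must contain a main component. So the type is a star. Each outer vertex is part of one fibre piece, and balancing gives the stated description.
\end{proof}

\subsection{The remaining terms}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
By Lemma~\ref{lem:star} the gluing formula applies. An outer vertex carrying a marking of order $k$ contributes $1/k$ in genus zero and nothing in higher genus. This cancels the weight of its edge, and a point condition at the marking passes to the central vertex.

The other outer vertices determine some $\bk\vdash d$. A part $k$ of $d_i$ contributes its edge weight $k$ times \eqref{eq:cap}, and imposes the point condition $x_i$ on the central vertex. Let $r$ be the number of parts. By Theorem~\ref{thm:Bousseau} the central vertex contributes
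\[
\frac{\ri^{\,2-n-r}\,\sT(v_\bk)}{\prod_{j<n}|p_j|\prod_{k\in\bk}k}.
\]
Since $2\sin\frac{k\hbar}2=-\ri[k]$, summing over $\bk$ with weights $1/|\Aut\bk|$ shows that \eqref{eq:series} equals \eqref{eq:F}.
\end{proof}

\section{Applications}

\subsection{Topological vertex}

\subsubsection{The general formula}
Let $(S|D_1+D_2)$ be a two-component Looijenga pair and $\beta$ a class with $D_i\cdot\beta>0$. Suppose that $D_2^2\geq0$ and that $(S|D_1)$ deforms to a toric surface with a toric divisor, in the sense of \cite{Sch}. Let $\mathbf c=(c_1,\dots,c_r)$ be a partition of $D_1\cdot\beta$. Let $\bp$ consist of these contacts with $D_1$, followed by one full contact with $D_2$. Schuler constructs a toric Calabi--Yau threefold $X$ with a framed outer brane and a class $\beta'$. By \cite[Theorem~B]{Sch}, its open invariants satisfy
\[
\sum_g\hbar^{2g-2}\,\mathsf{OGW}_{g,\mathbf c,\beta'}(X)=\frac{(-1)^{(D_1+D_2)\cdot\beta+1}}{2\sin\frac{(D_2\cdot\beta)\hbar}2}\sum_g\hbar^{2g-1}\,\LGW_{g,\bp,\beta}(S|D_1+D_2).
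\]
Let $(Y|D)$ be a deformation of a corner blowup of this pair satisfying our Assumption~$\star$. Theorem~\ref{thm:main} with $n=r+1$ gives the following.

\begin{cor}\label{cor:vertex}
We have
\[
\sum_g\hbar^{2g-2+r}\,\mathsf{OGW}_{g,\mathbf c,\beta'}(X)=\frac{(-1)^{(D_1+D_2)\cdot\beta+1}\,\ri^{\,1-r}}{2c_1\cdots c_r\sin\frac{(D_2\cdot\beta)\hbar}2}\sum_\kappa\Disc_{\kappa,\bp,\beta}(Y,L)\,q^\kappa .
\]
\end{cor}

\subsubsection{Example: a line and a conic}
Let $D_1\subset\PP^2$ be the line at infinity and $D_2=\{xy=1\}$. The functions $(x,xy-1)$ give a toric model with a single blowup, in direction $m=(1,0)$, and $L=\{x>0,\ xy>1\}$. Curves of degree $c$ with full tangency have $p_1=(-c,-2c)$, $p_2=(0,2c)$ and $d=c$.

Here $\chi_m\circ f$ is a positive multiple of $(t-s_1)^{-4c}$. It takes a given negative value at $2c$ points of $\HH$, whose arguments as seen from $s_1$ are $\pi(2l+1)/4c$ for $0\leq l<2c$. A disc is a choice of $c$ of these points as the roots of $P$. Once $\eta$ and the translation are eliminated, the equations are holomorphic, so every disc counts with sign $+1$. By \eqref{eq:area} the $l$th point contributes $c-l-\frac12$ to the index. Hence
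\[
\sum_\kappa\Disc_{\kappa,\bp,\beta}(Y,L)\,q^\kappa=\prod_{l=1}^c\frac{[c+l]}{[l]} .
\]
This is the $q$-binomial coefficient found for this pair in \cite{BBvG}. Each of its $\binom{2c}{c}$ monomials is one disc.

\subsection{BPS invariants}

Let $n=1$, let $\beta$ be primitive, and put $w=|p_1|$. Up to sign, the BPS polynomial of \cite[Section~8]{Bou20} is
\[
\Omega_\beta=2\sin\tfrac\hbar2\,\sum_g\hbar^{2g-1}\,\LGW_{g,\bp,\beta}(Y|D)=[1]\,F(q).
\]

\begin{thm}\label{thm:BPS}
The function $\Omega_\beta=\sum_l\Omega_{\beta,l}\,q^l$ is a symmetric Laurent polynomial with exponents in $\frac{w-1}2+\Z$. For positive $\kappa\in\frac w2+\Z$ we have
\[
\Disc_{\kappa,\bp,\beta}(Y,L)=\sum_{l>\kappa}\Omega_{\beta,l}.
\]
Moreover, with $c_w$ as in Theorem~\ref{thm:B},
\[
\Omega_\beta=c_w\,\LGW_{0,\bp,\beta}(Y|D)+[1]\sum_{\kappa>0}[2\kappa]\,\Disc_{\kappa,\bp,\beta}(Y,L).
\]
\end{thm}

\begin{proof}
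Consider the term $F_\bk=\sT(v_\bk)/\prod_{k\in\bk}[k]$ of \eqref{eq:F}. By Propositions~\ref{prop:push} and~\ref{prop:trop}, $[k]F_\bk$ is a Laurent polynomial for every part $k$: it is $\sN(\Sigma')$ for the datum in which that puncture lies on the boundary. The parts have greatest common divisor one, so $[1]F_\bk$ is a Laurent polynomial.

A tropical curve contributing to $F_\bk$ has one vertex fewer than $\bk$ has parts. So $F$ changes sign under $q^{1/2}\mapsto q^{-1/2}$. For $v,v'\in N$ we have $|v+v'|\equiv|v|+|v'|+\pair{v}{v'}$ modulo two. Hence $\sum_Vm_V+\sum_{k\in\bk}k\equiv w$ modulo two, and the exponents in the expansion of $F$ lie in $\frac w2+\Z$. This proves the first assertion.

The second follows from Theorem~\ref{thm:main} and the expansion $1/[1]=q^{-1/2}+q^{-3/2}+\cdots$.

For the third, Theorem~\ref{thm:main} shows that $R=F-\sum_{\kappa>0}[2\kappa]\,\Disc_{\kappa,\bp,\beta}(Y,L)$ is bounded at $q=\infty$. So $[1]R$ is a symmetric Laurent polynomial whose exponents lie in $\frac{w-1}2+\Z$ and have absolute value at most $\frac12$. It is therefore a multiple of $c_w$. Setting $q=1$ identifies the multiple as $\Omega_\beta(1)=\LGW_{0,\bp,\beta}(Y|D)$.
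\end{proof}

Dividing the last formula by $2\sin\frac\hbar2$ gives Theorem~\ref{thm:B}.

\subsubsection{Example}
Take two blowups with $\pair{m_1}{m_2}=r>0$ and $d=(1,1)$, so that $\Omega_\beta=[r]/[1]$. For $0<\kappa<\frac r2$ with $\kappa\in\frac r2+\Z$, the theorem gives a signed count of $\frac r2-\kappa$ discs. These can be seen directly. Put $\alpha=\arg(\zeta_1-\bar\zeta_2)$ and $\delta=\arg(\zeta_1-\zeta_2)$. By \eqref{eq:area} we have $\alpha=\frac\pi2+\frac{\pi\kappa}r$. Both points lie in $\HH$ exactly when $\alpha<\delta<2\pi-\alpha$. The absolute values of the two equations determine $\eta$ and the scale, and their phases reduce to $r(\alpha+\delta)\equiv\pi$ modulo $2\pi$. This congruence has exactly $\frac r2-\kappa$ solutions in the given interval.

\end{document}
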